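\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\spec}{spec}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bk}{\mathbf k}
\newcommand{\bT}{\mathbf T}
\newcommand{\lle}{\preccurlyeq}

\begin{document}
\title{\scshape Plancherel distribution of Satake parameters on $\GL_N$:\\ the exact rate and large Hecke operators}
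\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the rate at which the Satake parameters of Maass cusp forms on $\GL_N$, $N\ge3$, counted smoothly with generic spectral parameter of size $T$, approach the $p$-adic Plancherel measure. It is exactly $T^{1-N}\log T$, and we identify the secondary term. The optimal exponent persists, unconditionally, for all normalized Hecke operators of $L^1$-norm up to $T^{3N^2/4-2N}$. On $\GL_3$ the error term $T^{14/3}(m_1m_2)^{1/2}$ of Buttcane and Zhou becomes $T^3+m_1m_2/T$.
\end{abstract}

\section{Introduction}

The number of Hecke--Maass cusp forms for $\SL_N(\Z)$ with spectral parameter at most $T$ has order $T^d$, where $d=d_N=N(N+1)/2-1$; see M\"uller \cite{Mu}. Their Satake parameters at a prime $p$ become equidistributed with respect to the Plancherel measure $\mu_p$. Matz and Templier \cite{MT} proved this with the Arthur trace formula. Buttcane and Zhou \cite{BZ} proved it for $N=3$ by removing the weight $L(1,F,\mathrm{Ad})^{-1}$ from the Kuznetsov formula.

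In this paper we find the exact rate of this equidistribution for every $N\ge3$. We also show that the optimal error term holds for Hecke operators whose size is a very large power of $T$.

We use the Arthur trace formula, but not its fine geometric expansion. The proof has three ingredients. First, the contribution of a conjugacy class is bounded almost independently of the Hecke operator, by counting chains of ideals in $\Z[X]$. Second, a class contributes only if its eigenvalues cluster at two opposite real points, and few integer polynomials have such roots. Third, the largest Eisenstein terms are rewritten as traces on smaller groups, which replaces the Ramanujan conjecture.

The unfolding along a cyclic vector in the first step goes back to Jacquet and Zagier \cite{JZ}. The link between orbital integrals and ideal counting is due to Yun \cite{Yu}, and ideals of two-dimensional regular local rings were counted by Lustig \cite{Lu}. The localization in the second step is in the spirit of Duistermaat, Kolk and Varadarajan \cite{DKV}.

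\subsection{Equidistribution with an error term}
On $\GL_2$, Plancherel equidistribution is due to Sarnak \cite{Sa}, Conrey--Duke--Farmer \cite{CDF} and Serre \cite{Se}. With the weight $L(1,F,\mathrm{Ad})^{-1}$ the limit is the Sato--Tate measure; see \cite{BBR} for $\GL_3$.

Let $Q$ be the size of the Hecke operator, defined in \eqref{Q}. The main term has order $T^d$. The error term is $T^{d-1/2}Q^{O(1)}$ in \cite{MT}, and essentially $T^{14/3}Q^{1/2}$ in \cite{BZ}. Finis and Matz \cite{FM} obtained $T^{d-1}Q^{1+\epsilon}$, with a factor $\log^2T$ if $N=3$. The papers \cite{MT,FM} allow sharp cut-offs, and \cite{FM} treats other groups and levels. We use smooth weights supported away from the walls, as in \cite{BZ}.

Smoothing alone does not go far. By \eqref{second} below, a bound of the shape $T^aQ$ must have $a>d-N+1$, so it is trivial beyond $Q=T^{N-1}$. Our range also passes $Q=T^d$, the point where the eigenvalue of the constant function reaches the size of the family.

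\subsection{Hecke--Maass cusp forms on $\GL_N$}
Let $F$ run over the cuspidal representations of $\mathrm{PGL}_N(\A_\Q)$ that are spherical at every place. For even $N$ these are the even forms. Let $\mathsf T$ be the diagonal torus of $\SL_N(\C)$, let $\mathsf T_0$ be its maximal compact subgroup, let $W=S_N$, and put $\mathfrak a^*=\{\mu\in\R^N:\sum\mu_i=0\}$. The form $F$ has Satake parameters $\alpha_F(p)\in\mathsf T/W$ and a spectral parameter $\mu_F\in\mathfrak a^*_\C/W$, with gamma factor $\prod_i\Gamma_\R(s+\mu_{F,i})$.

For $m=(m_1,\dots,m_{N-1})\in\mathbb N^{N-1}$ put $k_i=m_i\cdots m_{N-1}$, $k_N=1$, and $\lambda_p=(v_p(k_1),\dots,v_p(k_N))$. The Fourier coefficients are $A_F(m)=\prod_ps_{\lambda_p}(\alpha_F(p))$, where $s_\lambda$ is the Schur polynomial. Define
\begin{equation}\label{Q}
Q=Q(m)=\prod_jm_j^{j(N-j)/2},\qquad \ell(m)=\prod_jm_j^{\min(j,N-j)}.
\end{equation}
Let $\theta_n$ be an exponent such that all Satake parameters of cusp forms on $\GL_{n'}$, $n'\le n$, have modulus at most $p^{\theta_n}$. By \cite[Appendix 2]{Ki} and \cite{LRS} we may take
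\begin{equation}\label{theta}
\theta_1=0,\quad\theta_2=\tfrac7{64},\quad\theta_3=\tfrac5{14},\quad\theta_4=\tfrac9{22},\quad\theta_n=\tfrac12-\tfrac1{n^2+1}\quad(n\ge5).
\end{equation}

\subsection{A family of test functions and the main theorems}
Fix a compact $W$-invariant set $\Omega\subset i\mathfrak a^*$ that does not meet the walls $\mu_i=\mu_j$, and a small $\varepsilon>0$. A smooth $W$-invariant function $h$ on $i\mathfrak a^*$ is \emph{admissible} if it is supported in $T\Omega$ and its derivatives of order $j\ge0$ are $O_j(T^{j(\varepsilon-1)})$. We put $h=0$ off $i\mathfrak a^*$. Up to a negligible error, the functions $h_T$ of \cite{BZ} are admissible. Write
$$\cS(m,h)=\sum_FA_F(m)h(\mu_F),\qquad \cV(h)=c_N\int_{i\mathfrak a^*}h(\mu)\spec(\mu)\,d\mu .$$
Here $\spec(\mu)=\prod_{i<j}|(\mu_i-\mu_j)\tan\frac\pi2(\mu_i-\mu_j)|$, and $c_N>0$ is the constant in Weyl's law. Let $\mu_p'$ be the Plancherel measure of the Levi subgroup $\GL_{N-1}\times\GL_1$, defined in Section \ref{planch}, and put
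$$\fM(m)=\prod_p\int s_{\lambda_p}\,d\mu_p,\qquad \fM'(m)=\prod_p\int s_{\lambda_p}\,d\mu_p'.$$

\begin{theorem}\label{rate}
Let $N\ge3$, and let $h_0\ge0$ be a nonzero smooth $W$-invariant function supported in $\Omega$. There is $c=c(N,h_0)>0$ such that, for every prime $p$ and every symmetric Laurent polynomial $\phi$,
$$\frac{\sum_F\phi(\alpha_F(p))\,h_0(\mu_F/T)}{\sum_Fh_0(\mu_F/T)}=\int\phi\,d\mu_p+c\,\frac{\log T}{T^{N-1}}\Big(\int\phi\,d\mu_p-\int\phi\,d\mu_p'\Big)+O_{p,\phi,h_0}\Big(\frac1{T^{N-1}}\Big)$$
as $T\to\infty$.
\end{theorem}

For the adjoint character $\phi$ the bracket equals $p^{1-N}-1$, so this rate is exact.

We write $X\lle Y$ for $X\ll(TQ)^{C\varepsilon}Y$, where $C$ depends only on $N$. The implied constant may depend on $N$, $\Omega$, $\varepsilon$ and the constants in the definition of admissibility. Put
$$\kappa_N=\lfloor(N-1)^2/4\rfloor,\qquad \kappa=\max\{1,\lfloor(N-3)^2/4\rfloor\}.$$

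\begin{theorem}\label{uniform}
Let $N\ge3$ and $T\ge2$. For every admissible $h$ and every $m$,
\begin{equation}\label{main}
\cS(m,h)-\fM(m)\cV(h)\lle T^{N(N-1)/2}+Q\,T^{-\kappa}.
\end{equation}
We also have
\begin{equation}\label{main2}
\cS(m,h)-\fM(m)\cV(h)\lle T^{N(N-1)/2}\,\ell(m)^{\theta_{N-1}}+Q\,T^{-\kappa_N}.
\end{equation}
\end{theorem}

By Theorem \ref{rate}, the exponent $\binom N2=d-N+1$ cannot be lowered. For $N=3$ the bound is $T^3+m_1m_2/T$. It is nontrivial up to $m_1m_2=T^6$, compared with $T^{2/3}$ in \cite{BZ} and $T$ in \cite{FM}. We do not claim that the second term is sharp; see Remark \ref{rem}.

\section{Representation theory and Hecke operators}

\subsection{Plancherel measure}\label{planch}
For a standard Levi subgroup of $G=\GL_N$, consider the probability measure on $\mathsf T_0$ with density proportional to $\prod_\beta(1-e^\beta)/(1-p^{-1}e^\beta)$, where $\beta$ runs over the roots of the Levi subgroup. Its image in $\mathsf T_0/W$ is $\mu_p$ for $G$ itself, and $\mu_p'$ for $\GL_{N-1}\times\GL_1$. Let $U_1\cong\mathbb G_a^{N-1}$ be the unipotent radical of a parabolic subgroup with the latter Levi subgroup.

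\subsection{Hecke operators}
Give $G(\hat\Z)$ volume one. Let $\tau_m$ be the spherical function on $G(\A_f)$ with Satake transform $s_{\lambda_p}$ at each $p$. Let $t_k$ be $k^{-(N-1)/2}$ times the characteristic function of the integral matrices with determinant in $k\hat\Z^\times$. For a tuple $\bk=(k_1,k_2,\dots)$ put $t_\bk=t_{k_1}*t_{k_2}*\cdots$. Finally put
$$D=k_1\cdots k_N\le Q^2,\qquad z=D^{1/N},\qquad \Delta_j=k_{N-j+1}\cdots k_N.$$

\begin{lemma}\label{hecke}
\emph{(a)} We have $0\le\tau_m\le t_\bk$ and $Q\le\|\tau_m\|_1\ll Q^{1+\epsilon}$.

\emph{(b)} If a conjugate of $\gamma\in G(\Q)$ lies in the support of $\tau_m$, then its characteristic polynomial $X^N+a_1X^{N-1}+\dots+a_N$ satisfies
\begin{equation}\label{div}
a_j\in\Delta_j\Z,\qquad a_N=\pm D.
\end{equation}

\emph{(c)} If $z\in\Z$, then $\tau_m(z)=\fM(m)$ and $\int_{U_1(\A_f)}\tau_m(zu)\,du=\fM'(m)$. Otherwise $\fM(m)=\fM'(m)=0$.
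\end{lemma}
\begin{proof}
We use \cite[Chapters III and V]{Ma}. The function with transform $s_\lambda$ is supported on the double cosets of $p^\nu$ with $\nu\le\lambda$. Its value there is $p^{-\langle\nu,\rho\rangle}K_{\lambda\nu}(1/p)\ge0$, where $K_{\lambda\nu}$ is the Kostka--Foulkes polynomial. Hence all $j\times j$ minors on the support are divisible by $\Delta_j$, which gives (b).

The transform of $t_{p^j}$ is $s_{(j)}$, and $\prod_is_{(\lambda_i)}-s_\lambda$ is a nonnegative combination of Schur polynomials. Also $\|\tau_m\|_1=\prod_ps_{\lambda_p}(p^\rho)$ and $\prod_ps_{\lambda_p}(1)\ll Q^\epsilon$. This gives (a). Part (c) is Plancherel inversion on $G$ and on $\GL_{N-1}\times\GL_1$.
\end{proof}

The normalized coefficient $a_j/z^j$ lies in $Q_j^{-1}\Z$, where
$$Q_j=Q_j(m)=z^j/\Delta_j=\prod_im_i^{\min(ij,(N-i)(N-j))/N}.$$

\begin{lemma}\label{tent}
For real $m_i\ge1$ the sequence $\log Q_j$ is concave, $Q_1\cdots Q_{N-1}=Q$, and $\ell(m)=Q_{\lfloor N/2\rfloor}Q_{\lceil N/2\rceil}$. Moreover, for $l\le N/2$,
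$$Q^{\min(j,N-j)/\binom N2}\le Q_j\le Q^{2/N},\qquad Q_lQ_{N-l}\ge Q^{2\min\{1/(N-1),\,l/\lfloor N^2/4\rfloor\}}.$$
\end{lemma}
\begin{proof}
By multiplicativity we may assume that only $m_{N-r}$ exceeds $1$. Then $\log_QQ_j=\frac2N\min(\frac jr,\frac{N-j}{N-r})$. The sum of the values at $l$ and $N-l$ is $2l/(r(N-r))$ if $l\le r\le N-l$, and $2/\max(r,N-r)$ otherwise. All the claims follow.
\end{proof}

\subsection{A generating series for chains of ideals}
The next bound is uniform in the polynomial, which need not be separable.

\begin{lemma}\label{ideals}
Let $P\in\Z[X]$ be monic of degree $n\le N$, let $R=\Z[X]/(P)$, and let $|P(0)|=D=k_1\cdots k_N$ be any factorization into positive integers. For $s>1$,
$$\sum[L_0:R]^{-s}\ll_{N,s,\epsilon}D^\epsilon,$$
where the sum is over chains of lattices $L_0\supset L_1\supset\dots\supset L_N=XL_0$ in $R\otimes\Q$ with $L_0\supset R$ and $[L_{i-1}:L_i]=k_i$.
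\end{lemma}
\begin{proof}
The ring $R$ is self-dual for the pairing given by the coefficient of $X^{n-1}$ in a product. Let $H_i\subset\Z[X]$ be the inverse image of $XL_{N-i}^\vee\subset R$. Then $H_0\supset\dots\supset H_N\supset XH_0$ are ideals, the $H_i$ contain $P$, their successive indices are prescribed, and $H_0$ has index $[L_0:R]$.

Such a chain is determined by its localizations at the maximal ideals $\mathfrak m=(p,y)\ni P$. There are at most $n$ of these above each $p$. If $X\notin\mathfrak m$, the local chain is constant and we put $l=0$. If $X\in\mathfrak m$, then $p\mid D$ and we put $y=X$ and $l=N$. Let $A=\Z[X]_{\mathfrak m}$, with residue field of size $q$. We count chains $H_0\supset\dots\supset H_l\supset yH_0$ in $A$ with $[A:H_0]=q^k$.

Extend the chain to the left by $H_{i-l-1}=\{a:ya\in H_i\}$. The extended chain is still decreasing, and $H_i=A$ for very negative $i$. Let $p^{\nu_i}$ generate the image of $H_i$ in the discrete valuation ring $A/yA$. Then
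$$[A:H_i]=q^{\nu_i}[A:H_{i-l-1}].$$
So $(\nu_0,\nu_{-1},\dots)$ is a partition of an integer at most $(l+1)k$. Together with the prescribed indices it determines $\nu_1,\dots,\nu_l$. Hence there are $e^{O(\sqrt k)}$ sequences $(\nu_i)$.

The ideal $H_i$ is generated by $H_i\cap yA=yH_{i-l-1}$ and one lift of $p^{\nu_i}$ to $H_{i-1}$. Two such lifts differ by an element of $yH_{i-l-2}$. Given $\nu_i$ and the earlier ideals, there are therefore at most $[H_{i-l-2}:H_{i-l-1}]$ choices for $H_i$. The product of these indices over $i\le l$ is $[A:H_{-1}]\le q^k$. If $l=0$ and $k\ge1$, it is at most $q^{k-1}$.

Thus the local factor is $O_s(1)$ if $X\in\mathfrak m$, and $1+O_s(q^{-s})$ otherwise. The product of these factors is $O(D^\epsilon)$.
\end{proof}

\section{The proof of the main theorems}

Let $M=\GL_{n_1}\times\dots\times\GL_{n_r}$, $r\ge2$, run over the proper Levi subgroups up to conjugacy. Let $\sigma=(\sigma_i)$, where $\sigma_i$ is a Hecke--Maass cusp form on $\GL_{n_i}$ (trivial if $n_i=1$). For $s\in(i\R)^r$ with $\sum n_is_i=0$, the representation induced from $\bigotimes\sigma_i|\det|^{s_i}$ has a spectral parameter $\mu_{\sigma,s}$, Satake parameters $\alpha_{\sigma,s}(p)$ and coefficients $A_{\sigma,s}(m)$. The Eisenstein contribution of $M$ is
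\begin{equation}\label{JM}
\cJ_M=\sum_{\mathcal T}c_{M,\mathcal T}\sum_\sigma\int h(\mu_{\sigma,s})A_{\sigma,s}(m)\prod_{\{i,j\}\in\mathcal T}\operatorname{Re}\frac{\Lambda'}{\Lambda}(1+s_i-s_j,\sigma_i\times\tilde\sigma_j)\,|ds|.
\end{equation}
Here $\mathcal T$ runs over the trees on $\{1,\dots,r\}$, and $\Lambda$ is the completed Rankin--Selberg $L$-function. The constants $c_{M,\mathcal T}$ come from the trace formula and are positive if $r=2$. Put
$$\cJ=\cS(m,h)+\sum_M\cJ_M,\qquad \cV'(h)=\int_{i\mathfrak a^*} h(\mu)\prod_{i<j<N}|\mu_i-\mu_j|\,d\mu.$$
Sections \ref{ATF} and \ref{last} contain the proof of the following theorem.

\begin{theorem}\label{TF}
\emph{(a)} Let $N\ge2$, let $h$ be admissible, and let $Q\le T^{O(1)}$. Then
$$\cJ-\fM(m)\cV(h)\lle T^{\binom N2}+QT^{-\kappa_N}.$$
\emph{(b)} Let $N\ge3$, let $m$ be fixed, and let $h=h_0(\cdot/T)$. With a constant $c_1>0$ depending only on $N$,
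$$\cJ=\fM(m)\cV(h)-c_1\fM'(m)\cV'(h)\log T+O\big(T^{\binom N2}\big).$$
\end{theorem}

We use two standard facts. The number of cusp forms on $\GL_n$ with parameter $O(T)$ is $O(T^{d_n})$ \cite{Mu}. For parameters $O(T)$, the integral of $|\operatorname{Re}\frac{\Lambda'}{\Lambda}(1+it,\sigma_i\times\tilde\sigma_j)|$ over a unit interval in $|t|\ll T$ is $O(\log T)$ \cite{Mu,FLM2}.

\begin{lemma}\label{eis}
Let $h$ be admissible and $Q\le T^{O(1)}$.

\emph{(a)} We have $\cJ_M\lle T^{d-u(M)}\ell(m)^{\theta_{\max n_i}}$, where $u(M)=\sum_{i<j}n_in_j$.

\emph{(b)} We have $\cJ_M\lle1+T^{r-1}\sup\prod_i|\cS(m^{(i)},h_i)|$. The $i$-th factor is a sum on $\GL_{n_i}$, equal to $1$ if $n_i=1$. The supremum is over orderings of the blocks, over a uniformly admissible family of $h_i$ (with $2\varepsilon$ for $\varepsilon$), and over $m^{(i)}$ with
\begin{equation}\label{dom}
Q_j(m^{(i)})\ll Q_{n_1+\dots+n_{i-1}+j}(m)\qquad(0<j<n_i).
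\end{equation}
\end{lemma}
\begin{proof}
Part (a) follows from the two facts above, from $A_{\sigma,s}(m)\ll Q^\epsilon\ell(m)^{\theta_{\max n_i}}$, and from $r-1+\sum d_{n_i}=d-u(M)$.

For (b), write each factor in \eqref{JM} as a gamma term plus two conjugate Dirichlet series. The gamma term is a smooth function of $\mu_{\sigma,s}$ whose derivatives of order $j$ on $T\Omega$ are $O(T^{-j}\log T)$. The choice of one of the two series orients the edge, say $i\to j$. That series is
\begin{equation}\label{dir}
-\frac12\sum_{k=p^l}\frac{\log p}k\sum_{a,b}\Big(\frac{\alpha_{\sigma,s}(p)_a}{\alpha_{\sigma,s}(p)_b}\Big)^l,
\end{equation}
with $a$ in block $i$ and $b$ in block $j$.

To justify the expansion, replace $1$ by $1+\delta$ in the argument and let $\delta\to0$. There are no zeros on the $1$-line, and the possible pole lies outside the support of $h$. The terms $k\le x$ of \eqref{dir} have absolute sum $O(\log xT)$, by Cauchy--Schwarz and the bound $-\frac{L'}L(1+\delta,\sigma_i\times\tilde\sigma_i)\le\delta^{-1}+O(\log T)$. The differences $s_i-s_j$ along the edges are coordinates for $s$. If the largest $k$ exceeds $(2Q)^C$, integration by parts saves any power of $T^{1/2}\log k$. So the series may be integrated termwise and cut off at $k\le(2Q)^C$. The remaining weights $(\log p)/k$ have sum $\lle1$.

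Fix the orientations and the prime powers. Since $\mathcal T$ is a tree, we can order the blocks so that $i\to j$ implies $i<j$. At each $p$ we now have a virtual character of the dual Levi subgroup. Each of its weights is a weight of $s_{\lambda_p}$ plus a sum of roots $e_a-e_b$, with $a$ in an earlier block than $b$. Decomposing into irreducible characters gives $\lle1$ terms
$$\pm\prod_iA_{\sigma_i}(m^{(i)})D_i^{-s_i},\qquad D_i\in\Q_{>0},\quad\prod_iD_i=D.$$
The $s$-integral is negligible unless $D_i\asymp z^{n_i}$ for all $i$.

Let $\xi_p$ be the highest weight of such a term at $p$. Let $I$ consist of the blocks before the $i$-th and of the positions of the $j$ smallest entries of $\xi_p$ in block $i$. Each added root has nonnegative sum over $I$. Hence $\sum_{a\in I}\xi_{p,a}\ge v_p(\Delta_{|I|})$. Multiplying over $p$ gives
$$D_1\cdots D_{i-1}\cdot D_i^{j/n_i}/Q_j(m^{(i)})\ge\Delta_{|I|},$$
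which is \eqref{dom}.

Finally, as a function of $(\mu_{\sigma_i})$ the $s$-integral is $(T\log T)^{r-1}$ times a function with admissible support and derivatives. We separate the variables by Fourier inversion, insert smooth cut-offs, and symmetrize. Only frequencies up to $T^{2\varepsilon-1}$ matter, so this costs a factor $\lle1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
If $Q>T^{2N^2}$, the trivial bound $T^dQ^{1/2+\epsilon}$ suffices. So let $Q\le T^{2N^2}$. Theorem \ref{TF}(a) and Lemma \ref{eis}(a) give \eqref{main2}, since $u(M)\ge N-1$. The same argument on $\GL_2$, together with the trivial bound, gives
\begin{equation}\label{S2}
\cS(m'',h'')\lle\min\{T^2+Q'',\,T^2Q''^{\,7/32}\},\qquad Q''=Q(m'').
\end{equation}

To prove \eqref{main} we bound each $\cJ_M$. By Lemma \ref{tent}, every bound below is majorized by monomials $T^aQ^b$ with $0\le b\le1$. It is enough to check that these are at most $T^{\binom N2}$ when
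$$Q=T^S,\qquad S=\tbinom N2+\kappa.$$
For this value $T^{\min(j,N-j)}\le Q_j\le T^y$, where $y=2S/N$. By \eqref{dom} and Lemma \ref{tent}, we have $\ell\ll T^{2y}$ for $m$ and for every index derived from it.

\emph{The case $N=3$.} The torus contributes $\lle T^2$. For $M=\GL_2\times\GL_1$, the coefficient $A_{\sigma,s}(m)$ is bounded by a sum of $\lle1$ terms $|A_{\sigma_1}(n)|$ with $n\mid Q$. Kuznetsov's mean value theorem \cite{Ku} and Iwaniec's lower bound for the first Fourier coefficient \cite{Iw} give $\sum_{\sigma_1}|A_{\sigma_1}(n)|^2\lle T^2+n^{1/2}$. Thus $\cJ_M\lle T^3+T^2Q^{1/4}$, which is acceptable since $S=4$.

\emph{The case $N=4$.} Here $S=7$. Types other than $(3,1)$ contribute $\lle T^{5+7y/32}\le T^6$ by Lemma \ref{eis}(a). For type $(3,1)$, Lemma \ref{eis}(b) and the case $N=3$ give $T(T^5+Q'/T)$ with $Q'\ll Q/T$. This is $\ll T^6$.

\emph{The case $N\ge5$.} Now $\kappa=\kappa_{N-2}$. Put $\theta=\theta_{N-3}$. If all blocks have size at most $N-3$, then $u(M)\ge3(N-3)$, and Lemma \ref{eis}(a) suffices provided that
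\begin{equation}\label{c1}
2\theta y\le2N-8.
\end{equation}

For type $(N-1,1)$, apply Lemma \ref{eis}(b) and then Theorem \ref{TF}(a) on $\GL_{N-1}$, where the new index has size $\ll Q/T$. The main and error terms contribute $\lle T^{\binom N2}+QT^{-\kappa_{N-1}}$. The Levi subgroups of $\GL_{N-1}$ of type other than $(N-2,1)$ contribute $\lle T^{\binom N2-2N+6+2\theta y}$. To type $(N-2,1)$ we apply Lemma \ref{eis}(b) again.

We also apply Lemma \ref{eis}(b) to the types $(N-2,1,1)$ and $(N-2,2)$. It remains to bound $T^2|\cS'|$ and $T|\cS'\cS''|$, where $\cS'$ is a sum on $\GL_{N-2}$ of size $Q'$ and $\cS''$ is a sum on $\GL_2$ of size $Q''$. By \eqref{main2},
$$\cS'\lle Q'T^{-\kappa}+T^{\binom N2-N}+T^{\binom N2-2N+3+2\theta y}.$$
In the first case \eqref{dom} omits two of the $Q_j$, so $Q'\ll Q/T^2$. In the second case, up to the symmetry $j\mapsto N-j$, it gives $Q'\ll Q/(Q_1Q_2)\le Q/T^3$ and $Q'Q''\ll Q/Q_2\le Q/T^2$. By the first bound in \eqref{S2}, the term $Q'T^{-\kappa}$ is acceptable in both cases. For the other two terms we use the second bound in \eqref{S2} and $Q''\ll T^y$. They are acceptable, as is the term left from $\GL_{N-1}$, if
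\begin{equation}\label{c2}
\tfrac7{32}y\le N-3,\qquad(2\theta+\tfrac7{32})y\le2N-6.
\end{equation}

For $N\ge10$, both \eqref{c1} and \eqref{c2} follow from $2\theta\le1$ and $y\le\frac32N-4+\frac9{2N}$. For smaller $N$ the values are
$$\begin{array}{c|ccccc}N&5&6&7&8&9\\\hline y&22/5&17/3&50/7&17/2&10\\2\theta&7/32&5/7&9/11&12/13&35/37\end{array}$$
and the only failure is \eqref{c1} for $N=6$. In that case every relevant type except $(3,3)$ has $u(M)\ge11$, so \eqref{c2} suffices. For type $(3,3)$, the Satake parameters of each block have moduli $x,1,1/x$. We may therefore replace $\ell(m)$ by $m_1m_2^2m_3^2m_4^2m_5\le Q^{1/2}$. This gives $T^{11}Q^{5/28}\le T^{15}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Fix $m$ and let $h=h_0(\cdot/T)$, which is admissible for every $\varepsilon$. By Lemma \ref{eis}(a), all types other than $(N-1,1)$ contribute $O(T^{\binom N2})$.

For type $(N-1,1)$ we expand as in the proof of Lemma \ref{eis}(b). Only boundedly many terms of \eqref{dir} survive, and each contributes $O(T^{\binom N2})$. By Stirling's formula the gamma term is $\frac{N-1}2\log T+O(1)$ on $T\Omega$. So, up to $O(T^{\binom N2})$, the term $\cJ_M$ is a positive constant times
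$$\log T\sum_\sigma\int h(\mu_{\sigma,s})A_{\sigma,s}(m)\,|ds|.$$
The integral selects the terms $A_{\sigma_1}(m^{(1)})$ with $D_2=z$. The sum of their Plancherel averages on $\GL_{N-1}$ is $\fM'(m)$. By Theorem \ref{TF}(a) and Lemma \ref{eis}(a) on $\GL_{N-1}$, we get $\cJ_M=c_2\fM'(m)\cV'(h)\log T+O(T^{\binom N2})$ with $c_2>0$. Theorem \ref{TF}(b) now gives
\begin{equation}\label{second}
\cS(m,h)=\fM(m)\cV(h)-(c_1+c_2)\fM'(m)\cV'(h)\log T+O\big(T^{\binom N2}\big).
\end{equation}
Up to negligible errors, $\cV(h)$ and $\cV'(h)$ are positive constant multiples of $T^d$ and $T^{d-N+1}$. Expand $\phi$ in Schur polynomials and divide by the case $m=(1,\dots,1)$.
\end{proof}

\begin{remark}\label{rem}
Under the Ramanujan conjecture for $\GL_n$, $n<N$, the bound \eqref{main2} gives \eqref{main} with $\kappa_N$ in place of $\kappa$. We have proved this unconditionally only for $N=3$. However, for $m=(n,1,\dots,1)$ the bound \eqref{main2} saves a power of $T$ unconditionally in the whole range $Q\le T^{\lfloor3(N^2-1)/4\rfloor-\delta}$, because \eqref{theta} gives $\frac32(N+1)\theta_{N-1}<N-1$. Deleting the second term of \eqref{main} altogether would prove the Ramanujan conjecture at every prime for the forms in the family.
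\end{remark}

\section{The Arthur trace formula}\label{ATF}

Put $[G]=G(\Q)\R_{>0}\backslash G(\A)$ and $K=\mathrm O(N)G(\hat\Z)$. To $x\in G(\A)$ attach the lattice $L_x=\Q^N\cap x_f\hat\Z^N$ with norm $|v|=\|x_\infty^{-1}v\|$. It has covolume $|\det x|^{-1}$. Let $X_N(Z)\subset[G]$ be the set where the successive minima of $L_x$ have ratios at most $Z$.

Let $\varpi_j$ be the fundamental weights. For $\bT\in\mathfrak a$, let $[G]_\bT$ be the set where, after $L_x$ is scaled to covolume one, every sublattice of rank $j$, $0<j<N$, has covolume greater than $e^{-\varpi_j(\bT)}$. It lies in $X_N(Z)$ with $\log Z\ll1+\|\bT\|$.

Arthur's distribution $J^\bT(\Phi)$ is a polynomial in $\bT$ of degree less than $N$, and the trace formula evaluates $J^0(\Phi)$ \cite{Ar}. Let $d(\bT)$ be the least value of a simple root on $\bT$. Finis and Lapid \cite{FL} proved that, for large $d(\bT)$,
\begin{equation}\label{FLeq}
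J^\bT(\Phi)=\int_{[G]_\bT}\sum_{\gamma\in G(\Q)}\Phi(x^{-1}\gamma x)\,dx+O\big(\|\Phi\|(1+\|\bT\|)^Ce^{-d(\bT)}\big).
\end{equation}
Here $\Phi$ is smooth, compactly supported modulo $\R_{>0}$, and invariant under $\R_{>0}G(\hat\Z)$. The norm $\|\Phi\|$ is a sum of $L^1$-norms of finitely many fixed derivatives.

We need two propositions about the integral in \eqref{FLeq}. Let $\fc$ be a conjugacy class in $\GL_n(\Q)$ with invariant factors $P_1,P_2,\dots$, where $P_{j+1}\mid P_j$. Define
$$E(\fc)=\sum_j(j-1)\deg P_j.$$
We have $E(\fc)\le\sum\binom e2$, where $e$ runs over the multiplicities of the complex eigenvalues. For non-scalar classes $E(\fc)\le\binom{n-1}2$. If $n\ge3$, equality holds only for a rational scalar plus a matrix of rank one.

For $z>0$ and $0<\eta\ll1$, let $b_\eta$ be the function on $\GL_n(\R)$ that equals $\eta^{-\binom n2}$ if all singular values lie in $(ze^{-\eta},ze^\eta)$, and vanishes otherwise.

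\begin{proposition}\label{class}
Let $n\le N$, $\bk\in\mathbb N^N$ and $D=\prod k_i$. Put $\Psi_\bk=b_\eta\otimes t_\bk$ on $\GL_n(\A)$. For every class $\fc$ and every $Z\ge2$,
$$I(\fc):=\int_{X_n(Z)}\sum_{\gamma\in\fc}\Psi_\bk(x^{-1}\gamma x)\,dx\ll_{N,\epsilon}(DZ)^\epsilon\eta^{-E(\fc)}.$$
\end{proposition}

\begin{proposition}\label{count}
Given $m$ and a large $T$, let $\fc$ run over the non-scalar classes in $G(\Q)$ that satisfy \eqref{div} and have all eigenvalues of the form $\pm z(1+O(1/T))$. Then
$$\sum_\fc T^{N-1+E(\fc)}\ll Q^\epsilon\big(T^{\binom N2}+QT^{-\kappa_N}\big).$$
\end{proposition}

The next three subsections prove these propositions. In Proposition \ref{class} we may assume that $z^n\asymp D$, since otherwise $I(\fc)=0$.

Consider a maximal parabolic subgroup with modulus $\delta$ and unipotent radical $U$, consisting of the matrices $u(B)=\left(\begin{smallmatrix}1&B\\0&1\end{smallmatrix}\right)$. For $g=\diag(g_1,g_2)$ we have
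\begin{equation}\label{const}
\delta(g)^{-1/2}\int_{U(\A)}\Psi_\bk(ug)\,du\ll\sum_{\bk'\bk''=\bk}\Psi_{\bk'}(g_1)\Psi_{\bk''}(g_2).
\end{equation}
At the finite places this is an equality, by the Satake transform. At infinity, $b_\eta(u(B)g)\ne0$ forces $B=O(\eta)$ and puts the singular values of $g_1$ and $g_2$ in the same interval.

\subsection{Classes with a cyclic vector}
\begin{lemma}\label{cyclic}
Let $P$ be monic of degree $n$, and let $s=1+\epsilon$. Then
$$\int_{[\GL_n]}\sum_{\gamma,v}\Psi_\bk(x^{-1}\gamma x)\Big(\frac{\covol L_x}{|v|^n}\Big)^sdx\ll D^{O(\epsilon)},$$
where $\gamma\in\GL_n(\Q)$ has characteristic polynomial $P$ and $v\in L_x$ is a cyclic vector for $\gamma$.
\end{lemma}
\begin{proof}
We may assume that $P\in\Z[X]$ and $|P(0)|=D$. The pairs $(\gamma,v)$ with $v\in\Q^n$ cyclic form one free $\GL_n(\Q)$-orbit. It contains $(\gamma_P,e_1)$, where $\gamma_P$ is the companion matrix. Write $|v|^{-ns}=ns\int_{|v|}^\infty t^{-ns}\,dt/t$ and unfold. The integral becomes a constant times $Z_fZ_\infty(s)$. By the definition of $t_\bk$, the factor $Z_f$ is $D^{-(n-1)/2}$ times the sum in Lemma \ref{ideals}. The other factor is
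$$Z_\infty(s)=\int_{x\in\GL_n(\R),\ \|x^{-1}e_1\|<1}b_\eta(x^{-1}\gamma_Px)\,|\det x|^{-s}\,dx.$$
The columns of $x^{-1}$ are $(x^{-1}\gamma_Px)^jx^{-1}e_1$, so $|\det x|^{-1}\ll z^{\binom n2}$. It therefore suffices to prove $Z_\infty(1)\ll|P(0)|^{(n-1)/2}$ for all real $P$. Since $b_\eta$ is lower semicontinuous, Fatou's lemma lets us assume that $P$ is separable.

The isomorphism $\R[X]/(P)\cong\mathcal A=\R^{r_1}\times\C^{r_2}$ has determinant of size $|\operatorname{disc}P|^{1/2}$. Make this change of basis and integrate first over the centralizer $\mathcal A^\times$. The inner integral is the volume of the unit ball. Thus
$$Z_\infty(1)\asymp|\operatorname{disc}P|^{1/2}\int_{\mathcal A^\times\backslash\GL_n(\R)}b_\eta(x^{-1}\gamma_Px)\,dx.$$
This is $|P(0)|^{(n-1)/2}$ times the orbital integral normalized by the Weyl discriminant. By parabolic descent and the archimedean part of \eqref{const}, it suffices to bound the latter for $n=1$, which is trivial, and for a multiple of a rotation by $\vartheta$ when $n=2$.

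The points of the hyperbolic plane that such a rotation moves by $O(\eta)$ form a disc of radius $r$ with $\sinh r\ll\eta/|\sin\vartheta|$. Its area is at most $2\pi\sinh r$. So the normalized integral is $\ll|\sin\vartheta|\,\eta^{-1}\sinh r\ll1$.
\end{proof}

\subsection{General classes}
\begin{proof}[Proof of Proposition \ref{class}]
We use induction on $n$. Call $v$ generic for $\gamma$ if its annihilator is $(P_1)$. The other vectors lie in at most $n$ proper subspaces. Let $\lambda$ be the last minimum of $L=L_x$. Counting in a reduced basis shows that $L$ has $\gg\lambda^n/\covol L$ generic vectors of length $O(\lambda)$. Hence
\begin{equation}\label{one}
1\ll\sum_{v\in L\text{ generic},\ |v|\ll\lambda}\frac{\covol L}{|v|^n}.
\end{equation}
Every term is $\gg Z^{-n}$, so it may be raised to the power $s$ at the cost of $Z^{n\epsilon}$. If $n_1:=\deg P_1$ equals $n$, then Lemma \ref{cyclic} finishes the proof.

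Now let $n_2=n-n_1>0$. For generic $v$, the space $V_1=\Q[\gamma]v$ has a $\gamma$-stable complement. The class $\fc_2$ induced on the quotient has invariant factors $P_2,P_3,\dots$, and $E(\fc)=n_2+E(\fc_2)$. Put $L_1=L\cap V_1$ and $L_2=L/L_1$. On the support of the integrand, $\gamma$ preserves $L$ and has norm $O(z)$. If we scale the first minimum of $L$ to be $1$, it follows that
\begin{equation}\label{range}
|v|\text{ and all successive minima of }L_1\text{ and }L_2\text{ lie between }(DZ)^{-C}\text{ and }(DZ)^C.
\end{equation}

Insert \eqref{one} and unfold the sum over $V_1$. Write $x=ugk$ with $g=\diag(x_1,x_2)$, so that $dx=\delta(g)^{-1}du\,dg\,dk$ and $L_i=L_{x_i}$. Write $\gamma=u(B)\gamma'$ with $\gamma'=\diag(\gamma_1,\gamma_2)$. A stable complement exists exactly when $B$ lies in the image $\mathcal W$ of the map $A\mapsto\gamma_1A\gamma_2^{-1}-A$. The sum over $B$ and the integral over $U(\Q)\backslash U(\A)$ combine to give
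$$\mathcal I=\int_{\mathcal W(\A)}\Psi_\bk(g^{-1}u(B)\gamma'g)\,dB,$$
where rational vector spaces carry their Tamagawa measures.

The codimension of $\mathcal W$ is $\sum_{j\ge2}\deg\gcd(P_1,P_j)=n_2$. For row vectors $\xi$ we have $\gamma_1^jv\xi\equiv v\xi\gamma_2^j$ modulo $\mathcal W$. Hence the matrices $v\xi$ form a rational complement to $\mathcal W$.

Consider the $\xi\in\A^{n_2}$ for which $\xi x_2$ is integral at all finite places and has norm less than $\eta/|v|$ at infinity. They form a set of measure $\asymp(\eta/|v|)^{n_2}\covol L_2$. Adding such a $v\xi$ to $B$ multiplies the argument of $\Psi_\bk$ on the left by $u(x_1^{-1}v\xi x_2)$. This preserves $t_\bk$ and changes the singular values by factors between $e^{-\eta}$ and $e^\eta$. We average over these $\xi$, replace $\eta$ by $2\eta$ in $\Psi$, and apply \eqref{const}. Since $\delta(\gamma')=1$ by the product formula,
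$$\delta(g)^{-1}\mathcal I\ll\frac{|v|^{n_2}}{\eta^{n_2}\covol L_2}\sum_{\bk'\bk''=\bk}\Psi_{\bk'}(x_1^{-1}\gamma_1x_1)\Psi_{\bk''}(x_2^{-1}\gamma_2x_2).$$
The first factor turns the weight in \eqref{one} into $\eta^{-n_2}\covol(L_1)/|v|^{n_1}$.

The variable $g$ runs over $[\GL_{n_1}]\times[\GL_{n_2}]\times\R$. By \eqref{range}, the last coordinate lies in an interval of length $O(\log DZ)$ and $x_2\in X_{n_2}((DZ)^{2C})$. Also by \eqref{range}, we may raise $\covol(L_1)/|v|^{n_1}$ to the power $s$. Apply Lemma \ref{cyclic} to $x_1$ and the induction hypothesis to $x_2$. There are $O(D^\epsilon)$ factorizations of $\bk$, so $I(\fc)\ll(DZ)^{O(\epsilon)}\eta^{-n_2-E(\fc_2)}$.
\end{proof}

\subsection{Characteristic polynomials}
\begin{proof}[Proof of Proposition \ref{count}]
Each polynomial belongs to $O(1)$ classes. Put $S=\log_TQ$ and $S_0=\binom N2+\kappa_N$. Except in the last paragraph, the $Q_j$ enter only through the fact that the values of $a_j/z^j$ are at least $1/Q_j$ apart. So we may increase $m_1$, as a real number, in the definition of the $Q_j$, and assume that $S\ge S_0$.

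By concavity we can list the indices as $j_1,\dots,j_{N-1}$ so that $q_i=\log_TQ_{j_i}$ is nondecreasing and every set $\{j_i,\dots,j_{N-1}\}$ is an interval. Put $w_i=1+\lfloor i/2\rfloor$, so that $\sum w_i=N-1+\kappa_N$.

We first check that $q_i\ge w_i$. If one of $j_1,\dots,j_i$ has $\min(j,N-j)\ge w_i$, this follows from Lemma \ref{tent}. Otherwise $i=2l$ is even, $N\ge3$, and both $l$ and $N-l$ occur among these indices. Since $S_0\ge2\lfloor N^2/4\rfloor$, the last inequality of Lemma \ref{tent} gives $q_i\ge\min(\frac{N+1}2,2l)\ge l+1$.

Fix $a_N$ and the number $t$ of roots near $+z$. Suppose that $P$ and $\tilde P$ also share $a_{j_1},\dots,a_{j_{i-1}}$. Then $z^{-N}(P-\tilde P)(zX)=X^cB(X)$ with $\deg B<N-i$. Cauchy's estimate on discs of radius $1/T$ gives
$$B^{(l)}(1)\ll T^{-(t-l)}\quad(l<t),\qquad B^{(l)}(-1)\ll T^{-(N-t-l)}\quad(l<N-t).$$
The $N-i$ strongest of these $N$ bounds are all $O(T^{-w_i})$. By Hermite interpolation, so are the coefficients of $B$. Hence $a_{j_i}$ has $O(T^{q_i-w_i})$ possible values once the earlier coefficients are fixed.

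Suppose that $P$ has $\nu$ distinct roots $x_i$, with given multiplicities $e_i$. By Newton's identities, $a_N$ and $a_{j_1},\dots,a_{j_{\nu-1}}$ determine $\prod x_i^{e_i}$ and the sums $\sum e_ix_i^l$, for $l$ in a set of $\nu$ consecutive integers containing $0$. The Jacobian of these $\nu$ nontrivial equations is a nonzero multiple of a Vandermonde determinant. By B\'ezout's theorem they leave $O(1)$ choices for $P$. If $\nu\ge2$ and $P$ has a rational root, that root divides $D$. After fixing it in $O(Q^\epsilon)$ ways, $\nu-2$ coefficients suffice.

If the last $k$ coefficients in our list are not needed, the classes in question contribute at most $O(Q^\epsilon)$ times $T$ to the power
$$S-\kappa_N+E-\sum_{i=1}^k(q_{N-i}-w_{N-i}).$$
The $k$ largest $q_i$ have sum at least $kS_0/(N-1)$. So it is enough to verify
\begin{equation}\label{star}
E+\sum_{i=1}^kw_{N-i}\le\frac{kS_0}{N-1}.
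\end{equation}

If there is a rational root, take $k=\min(N-\nu+1,N-1)$. Then $E\le\binom k2$, so the left side is at most $\sum_{i\le k}(i+\lfloor\frac{N-i}2\rfloor)$. These summands are nondecreasing, and their sum over $i\le N-1$ is $S_0$. This proves \eqref{star}.

If there is no rational root, take $k=N-\nu$. The case $k=0$ is trivial. Otherwise every multiplicity occurs at least twice, so $k\ge2$, $e_i\le k/2+1$ and $E\le k(k+2)/4$. At least $k/3$ of the numbers $N-1,\dots,N-k$ are odd. Thus the left side of \eqref{star} is at most $k(\frac N2+\frac{13}{12})$. For $N\ge6$ this suffices, because $S_0/(N-1)\ge\frac N2+\frac65$.

The only remaining case is $N=4$ and $P=(X^2+aX+b)^2$. Here we use the original $m$. We have $\Delta_2^2\mid D=b^2$ and $\Delta_2\mid a^2+2b$, so $\Delta_2\mid a^2$. This leaves $O(1+Q_2^{1/2}/T)$ values of $a$. Since $E\le2$ and $Q_2\le Q^{1/2}$, the contribution is $\ll T^5+T^4Q^{1/4}\ll T^6+QT^{-2}$.
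\end{proof}

\section{Proof of Theorem \ref{TF}}\label{last}

Put $\eta=T^{2\varepsilon-1}$. Cut off the Fourier transform of $h$ smoothly and radially to the ball of radius $\eta/2$, and call the resulting entire function $h^\sharp$. On $i\mathfrak a^*$ we have $h^\sharp-h\ll(T+\|\mu\|)^{-A}$. The same bound holds for $h^\sharp(\mu)$ if $\operatorname{Re}\mu$ is bounded and $\operatorname{Im}\mu$ lies on a wall.

Let $f$ be the spherical function on $G(\R)/\R_{>0}$ with transform $h^\sharp$, and put $\Phi=f\otimes\tau_m$. Spherical inversion and the Paley--Wiener theorem \cite{He} give
\begin{equation}\label{fb}
f(g)\ll T^d\eta^{\binom N2}b_\eta(g)\qquad(|\det g|=D).
\end{equation}

\subsection{The spectral side}
We use the spectral expansion of $J^0(\Phi)$ in \cite{FLM1}; see \cite{LM} for spherical functions on $\GL_N$. It is a sum over Levi subgroups $M$, discrete representations $\sigma$ of $M$, and Weyl elements $w$ fixing $\sigma$. Each term is an integral over the $w$-fixed $s$. Since $\Phi$ is bi-$K$-invariant, all operators reduce to scalars. Up to a bounded factor, the integrand is $h^\sharp(\mu_{\sigma,s})A_{\sigma,s}(m)$ times a sum of products of logarithmic derivatives of rank one intertwining scalars, taken along linearly independent roots.

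Suppose that $w\ne1$, or that $\sigma$ is residual or non-tempered at infinity. Then $\operatorname{Im}\mu_{\sigma,s}$ lies on a wall. These terms are negligible, because the number of $\sigma$ and the integrals of the logarithmic derivatives grow polynomially \cite{Mu,FLM2}. For the same reason we may replace $h^\sharp$ by $h$ in the other terms.

There the sets of roots are the trees $\mathcal T$. The scalars are $\Lambda(s,\sigma_i\times\tilde\sigma_j)/\Lambda(1+s,\sigma_i\times\tilde\sigma_j)$. By the functional equation, their logarithmic derivatives on $i\R$ are $-2\operatorname{Re}\frac{\Lambda'}\Lambda(1+s,\sigma_i\times\tilde\sigma_j)$. For $r=2$ the logarithmic derivative enters with a negative constant, as in the Maass--Selberg relation. This is \eqref{JM}, and so
$$J^0(\Phi)=\cJ+O(1).$$

\subsection{The geometric side}
Fix a smooth, compactly supported, bi-$\mathrm O(N)$-invariant probability density $\psi$ on $G(\R)/\R_{>0}$. Put $\tilde f(g)=\int\psi(y)f(y^{-1}gy)\,dy$ and $\tilde\Phi=\tilde f\otimes\tau_m$.

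\begin{lemma}\label{loc}
Let $|\det g|=1$. Then $\tilde f(g)\ll T^{-A}$ unless all eigenvalues of $g$ are $\pm1+O(\eta)$.
\end{lemma}
\begin{proof}
We may assume that $y_0^{-1}gy_0=k+O(\eta)$ with $y_0$ bounded and $k\in\mathrm O(N)$, since otherwise $\tilde f(g)=0$. For a point $y$ of the symmetric space and a full flag $b$, let $A(y,b)\in\mathfrak a$ be the horospherical distance. The zonal spherical functions satisfy
$$\varphi_\mu(y^{-1}gy)=\int e^{(\rho-\mu)(A(y,b))+(\rho+\mu)(A(gy,b))}\,db,$$
and $A(gy,b)-A(y,g^{-1}b)$ does not depend on $y$ \cite{He}. Insert this in the inversion formula for $f$, where only $\pm\mu\in T\Omega$ matter. The $y$-integral has phase $\mu(A(y,g^{-1}b)-A(y,b))$.

The gradient of $\mu(A(y,b))$, translated to the origin, is $\mathrm{Ad}(k')\mu$, where $k'\in\mathrm O(N)$ represents the flag $y^{-1}b$. Since $\Omega$ avoids the walls, $k'\mapsto\mathrm{Ad}(k')\mu/T$ is a uniformly bi-Lipschitz embedding of the flag manifold. So the phase has gradient of size $T\delta$, where $\delta$ is the distance from $b$ to $g^{-1}b$. Its higher derivatives are $O(T\delta)$. The $y$-integral is therefore $O((T\delta)^{-A})$.

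Thus $\tilde f(g)$ is negligible unless $g$, and hence $k$, moves some flag by $O(\eta)$. In an orthonormal basis adapted to that flag, $k=\diag(\pm1)+O(\eta)$. Gershgorin's theorem finishes the proof.
\end{proof}

Apply \eqref{FLeq} to $\tilde\Phi$, with $\bT$ in a unit ball on which $d(\bT)$ is at least a large multiple of $\log T$ and $\|\bT\|\ll\log T$. The error term is negligible, since $\|\tilde\Phi\|\le T^{O(1)}$. By Lemma \ref{hecke}(c), the scalars $\pm z$ contribute $\fM(m)\cV(h)+O(1)$.

For each $x$, only $T^{O(1)}$ elements $\gamma$ contribute. By Lemma \ref{loc} we may keep only the classes with eigenvalues $\pm z(1+O(\eta))$. By \eqref{fb}, Lemma \ref{hecke}(a) and Proposition \ref{class}, each of these contributes $\lle\eta^{-(N-1+E(\fc))}$. Proposition \ref{count}, with $1/\eta$ in place of $T$, gives
$$J^\bT(\tilde\Phi)-\fM(m)\cV(h)\lle T^{\binom N2}+QT^{-\kappa_N}.$$

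It remains to return to $\Phi$ and to $\bT=0$. Let $H$ be the Iwasawa projection. In Arthur's definition of $J^\bT$, conjugating $\Phi$ by $y$ amounts to replacing each cut-off $\hat\tau_P(H(x)-\bT)$ by $\hat\tau_P(H(x)+H(ky^{-1})-\bT)$, where $k$ is the $K$-component of $x$. Since $\psi$ is bi-invariant,
$$J^\bT(\tilde\Phi)=\int\psi(y)\,J^{\bT-H(y^{-1})}(\Phi)\,dy.$$
This is a fixed invertible operator on polynomials of degree less than $N$, and it fixes constants. Inverting it and extrapolating to $\bT=0$ costs $O(\log^{N-1}T)$. This proves Theorem \ref{TF}(a).

\subsection{The secondary term}
Now let $N\ge3$, fix $m$, and let $h=h_0(\cdot/T)$. Split the Fourier transform of $h^\sharp$ into dyadic shells and apply the Paley--Wiener theorem to each. With $o$ the origin of the symmetric space, this gives
\begin{equation}\label{decay}
f(g)\ll T^d(1+T\operatorname{dist}(go,o))^{-A}.
\end{equation}

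Apply \eqref{FLeq} to $\Phi$ itself, with $\varpi_j(\bT)=bj(N-j)\log T$ for a large constant $b$. Only boundedly many classes occur. By Proposition \ref{class} with small $\varepsilon$, those with $E(\fc)<\binom{N-1}2$ contribute $O(T^{\binom N2})$. For large $T$ the other non-scalar classes occur only if $z\in\Z$. They are the classes of $\gamma=\pm z\gamma_0$, where $\gamma_0$ is a transvection or a reflection. Such a class contributes
$$\int_{G_\gamma(\A)\backslash G(\A)}\Phi(x^{-1}\gamma x)V(x)\,dx,$$
where $V(x)$ is the measure of the set of $y\in G_\gamma(\Q)\R_{>0}\backslash G_\gamma(\A)$ with $yx\in[G]_\bT$.

Scale $L=L_{yx}$ to covolume one. Let $v\in L$ and $\xi\in L^*$ be primitive, with $\gamma_0-1$ proportional to $v\otimes\xi$. The product $\omega=|v||\xi|$ depends only on $x$, and $\omega\ll1$ on the support. We claim that, for a constant $c_\gamma>0$,
\begin{equation}\label{V}
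V(x)=c_\gamma\big(2b(N-1)\log T+\log\omega\big)+O(1)\qquad(T^{-2}\le\omega\ll1),
\end{equation}
and that $V(x)\ll\log T$ for smaller $\omega$.

The fibres of $y\mapsto\log|v|$ all have the same finite volume. The conditions defining $[G]_\bT$ for the sublattices $\Z v$ and $\ker\xi$ are $|v|,|\xi|>T^{-b(N-1)}$. They confine $\log|v|$ to an interval of length $2b(N-1)\log T+\log\omega$. It is enough to show that, for $\omega\ge T^{-2}$, the other conditions fail on a proportion $O(T^{-2})$ of each fibre.

By duality we may assume that $|v|\le|\xi|$, so $|v|\ll1$ and $|\xi|\ge1/T$. Let $L'$ be the dual of $L/\Z v$, scaled to covolume one. We show that $L'$ has a nonzero vector shorter than $\varrho=T^{-2}$ with probability $O(\varrho^{N-1})$.

For a reflection, $L'$ is Haar distributed, and this is Siegel's mean value theorem. For a transvection, $L'$ contains a rescaling $\xi'$ of $\xi$, of length $t\gg1/T$. The quotient $L'/\Z\xi'$ is Haar distributed with covolume $1/t$, and the extension is uniformly distributed. On average the quotient has $O(\varrho^{N-2}t)$ nonzero vectors shorter than $\varrho$. Each has a lift shorter than $\varrho$ with probability at most $2\varrho/t$. This gives the bound.

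Outside this event, all sublattices of the dual of $L'$ have covolume at least $T^{-C}$, where $C$ depends only on $N$. A sublattice of $L$ that meets $\Z v$ trivially then has covolume $\gg T^{-C}$. Any other sublattice of rank $j\ge2$ has covolume at least
$$T^{-C}|v|^{(N-j)/(N-1)}>T^{-C-b(N-j)}.$$
For large $b$ both bounds exceed $T^{-bj(N-j)}$. This proves \eqref{V}.

For a reflection we have $\omega\ge|\xi(v)|\ge1$, so $\log\omega=O(1)$. Taking $\gamma$ diagonal, the orbital integral of $|\Phi|$ is a constant times $\int_{U_1(\A)}|\Phi(\gamma u)|\,du$. By \eqref{decay} this is $O(T^{\binom N2})$.

For a transvection, use the Iwasawa decomposition and polar coordinates. On functions invariant under conjugation by $K$, the orbital integral at $\gamma_0$ is then a positive constant times the integral over $U_1(\A)\cong\A^{N-1}$. The constant is finite because $\zeta(N-1)$ is. In these coordinates $\omega$ is the product of the local norms of the vector $u$. By \eqref{decay},
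$$\int_{U_1(\A)}|\Phi(zu)|\,(1+|\log T\omega|)\,du\ll T^{\binom N2}.$$
So we may replace $V(x)$ by $c_\gamma(2b(N-1)-1)\log T$ throughout. By Lemma \ref{hecke}(c) and Plancherel inversion on the real Levi subgroup, $\int_{U_1(\A)}\Phi(zu)\,du$ is a positive constant times $\fM'(m)\cV'(h)$, up to a negligible error.

Altogether, for every fixed large $b$,
$$J^\bT(\Phi)=\fM(m)\cV(h)-c_1\fM'(m)\cV'(h)\log T+b\,\Xi+O_b\big(T^{\binom N2}\big),$$
where $c_1>0$ and $\Xi$ does not depend on $b$. The left side is a polynomial in $b$ of degree less than $N$. Interpolating from $N$ fixed values of $b$ to $b=0$ proves Theorem \ref{TF}(b). \qed

\end{document}
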